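\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\lp}{\mathsf{lp}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}

\title{A $1+O(\log k/k^2)$ Approximation for $k$-Edge-Connectivity,\\
and a $1+\Omega(1/k)$ Barrier for $k$-Vertex-Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $k$-Edge-Connected and $k$-Vertex-Connected Spanning Subgraph problems (kECSS and kVCSS), the input is an unweighted simple graph, and we look for a spanning subgraph of the required connectivity with as few edges as possible. Both problems become easier to approximate as $k$ grows. The best known factors are $1+\frac{1}{2k}+O(\frac1{k^2})$ for kECSS, by Gabow and Gallagher [SICOMP'12], and $1+\frac1k$ for kVCSS, by Cheriyan and Thurimella [SICOMP'00]. For edge connectivity in multigraphs, an error of order $1/k$ is known to be unavoidable.

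We show that the two problems have different orders of approximability. For kECSS we give a deterministic $1+O(\log k/k^2)$ approximation. Moreover, the optimal value can be estimated within $1+72/k^2$ in polynomial time, while estimating it within $1+c/k^2$ is NP-hard for some constant $c>0$. For kVCSS even $1+c/k$ is NP-hard, so the error of the Cheriyan--Thurimella algorithm is optimal up to a constant factor. The upper bounds rest on a form of necklace splitting that respects all the cuts of a graph at once.
\end{abstract}

\section{Introduction}

A network that must stay connected when some of its parts fail needs spare links, and its designer would like to buy as few of them as possible. We study the two simplest forms of this task. A graph is $k$-edge-connected (kEC) if no set of fewer than $k$ edges disconnects it. It is $k$-vertex-connected (kVC) if it has more than $k$ nodes and no set of fewer than $k$ nodes disconnects it. In the $k$-Edge-Connected Spanning Subgraph problem (kECSS), the input is an unweighted kEC graph $G=(V,E)$ with $n$ nodes, and we look for a smallest $F\subseteq E$ such that $(V,F)$ is kEC. The $k$-Vertex-Connected Spanning Subgraph problem (kVCSS) is defined in the same way. We write $\opt(G)$ for the optimal size. Graphs are undirected and simple unless we say otherwise.

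Both problems are APX-hard for $k=2$ \cite{CL99}, and that case has received most of the attention. For 2VCSS, a sequence of papers including \cite{KV94,HV17} led to the $4/3$ approximation of Bosch-Calvo, Grandoni and Jabal Ameli \cite{BGJ25}. Their algorithm takes a smallest edge set that meets the degree requirements and then repairs its connectivity, losing a constant number of edges per node. Later work has reduced this constant (see Section~\ref{sec:related}).

Cheriyan and Thurimella \cite{CT00} had shown that a constant loss per node can be achieved for every $k$. Since every solution has at least $kn/2$ edges, this is a relative error of order $1/k$. They obtained the factors $1+\frac1k$ for kVCSS and $1+\frac{2}{k+1}$ for kECSS. Gabow and Gallagher \cite{GG12} improved the latter to $1+\frac1{2k}+O(\frac1{k^2})$. Gabow, Goemans, Tardos and Williamson \cite{GGTW09} proved that for kECSS in \emph{multigraphs} the best possible factor is $1+\Theta(1/k)$, unless P=NP. To our knowledge, it has remained open whether a constant loss per node is necessary in the two original problems.

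We answer this question for both, and the answers differ. For edge connectivity, the loss per node tends to zero as $k$ grows (Section~\ref{sec:overview} outlines the proof).

\begin{theorem}\label{thm:algorithm}
There is a deterministic polynomial-time algorithm that, given $k\ge2$ and a kEC graph $G$, computes a kEC spanning subgraph with at most
\[
\opt(G)+(73+48\log k)\,\frac nk
\]
edges. In particular, kECSS admits a $1+O(\log k/k^2)$ approximation.
\end{theorem}

If only the optimal value is needed, the logarithm disappears. To \emph{estimate} $\opt(G)$ within a factor $\alpha$ means to compute a number between $\opt(G)$ and $\alpha\cdot\opt(G)$.

\begin{theorem}\label{thm:value}
Given $k\ge 2$ and a kEC graph $G$, one can compute in polynomial time a number $\lp(G)$ such that the kECSS optimum satisfies
\[
\lp(G)\le\opt(G)\le\lp(G)+\frac{36n}{k}\le\Big(1+\frac{72}{k^2}\Big)\lp(G).
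\]
\end{theorem}

The order $1/k^2$ is best possible, and no such improvement exists for vertex connectivity.

\begin{theorem}\label{thm:hardness}
There is an absolute constant $c>0$ such that the following tasks are NP-hard.
\begin{enumerate}\itemsep0pt
\item[(a)] For any fixed $k\ge2$, estimating the kECSS optimum within $1+c/k^2$.
\item[(b)] For any fixed $k\ge9$, estimating the kVCSS optimum within $1+c/k$.
\end{enumerate}
\end{theorem}

Thus the threshold for estimating the optimum is $1+\Theta(1/k^2)$ for kECSS and, by \cite{CT00}, $1+\Theta(1/k)$ for kVCSS. The same thresholds hold for finding a solution, up to the factor $\log k$ in Theorem~\ref{thm:algorithm}, which we do not know how to remove. Our results concern the dependence on $k$. We have not optimized the constants, and we do not improve the known algorithms for small $k$.

\subsection{Related Work}\label{sec:related}

For 2VCSS, the factor $4/3$ was improved in \cite{JKN26}. For 2ECSS, a $5/4$ approximation was given in \cite{B25} and slightly improved in \cite{HLL26}. The best factors announced so far are $9/7+\eps$ for 2VCSS and $59/48+\eps$ for 2ECSS. They combine the approximation scheme of Noguchi and Terao for square-free 2-matchings with a reduction of Jabal Ameli, see \cite{NT26}.

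With arbitrary edge costs, kECSS has a 2-approximation \cite{KV94,J01}, and the achievable factor does not tend to $1$ as $k$ grows, unless P=NP \cite{P10}. A recent line of work obtains optimal cost by giving up a constant amount of connectivity \cite{HKZ24,KS25,FKK26}. Our solutions have the full connectivity $k$.

Several of our tools have precedents. Gabow and Gallagher \cite{GG12} proved and used the fact that laminar families of minimum cuts are small in simple graphs. The same phenomenon underlies the minimum cut algorithm of Kawarabayashi and Thorup \cite{KT19}. Lemma~\ref{lem:laminar} is a coarse version of this fact for fractional solutions. Merging matchings along pieces of their alternating paths is a technique from multi-budgeted optimization \cite{CVZ11,GRSZ14}. In particular, Grandoni, Ravi, Singh and Zenklusen \cite{GRSZ14} use a topological splitting theorem to respect a constant number of budgets. Rounding by repeated halving, with geometrically decreasing errors, comes from discrepancy theory \cite{LSV86}.

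The necklace splitting theorem says that a necklace with $r$ types of beads can be divided fairly into two parts by breaking it in $r$ places, see Alon and West \cite{AW86}. Finding these places is PPA-complete \cite{FG19}. Alon and Graur \cite{AG21} gave a polynomial-time algorithm that needs a logarithmic factor more breaks. Our two halving lemmas follow these two results. The difference is that we have no short list of measures to split. We must satisfy exponentially many cut inequalities, and the ones that matter change with the splitting.

\subsection{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:hardness}, we fix $k\ge2$ and a kEC graph $G=(V,E)$. Note that $n>k$. Logarithms are in base $2$, and we set
\[
R:=\lfloor 6n/k\rfloor,\qquad\text{so that}\qquad 5n/k\le R\le 6n/k .
\]
For $S\subseteq V$, the set $\delta(S)$ consists of the edges with exactly one endpoint in $S$. For $F\subseteq E$ and $x\in\mathbb{R}^E$, we write $\chi^F$ for the incidence vector of $F$ and $x(F)=\sum_{e\in F}x_e$. We fix a node $v_0$, and a \emph{cut} is a nonempty set $S\subseteq V\setminus\{v_0\}$. It is a \emph{minimum cut of $x$} if it minimizes $x(\delta(S))$. Let
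\[
Q:=\{x\in[0,1]^E : x(\delta(S))\ge k\text{ for every cut }S\}.
\]
The integral points of $Q$ are the kEC spanning subgraphs. Two sets $S,T$ \emph{cross} if $S\cap T$, $S\setminus T$ and $T\setminus S$ are all nonempty. A family is \emph{laminar} if no two of its members cross.

We use the following known results.

\begin{fact}[\cite{NI92}]\label{fact:sparse}
A kEC spanning subgraph of $G$ with at most $kn$ edges can be found in polynomial time.
\end{fact}

\begin{fact}[{\cite[Chapter~6]{GLS88}}]\label{fact:gls}
For rational polytopes whose vertices have polynomial encoding length, linear optimization and separation are polynomial-time equivalent. Given an algorithm for either, one can find an optimal vertex in polynomial time. One can also write a given rational point of such a polytope in $\mathbb{R}^d$ as a convex combination of at most $d+1$ vertices in polynomial time.
\end{fact}

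\begin{fact}[Borsuk--Ulam, see \cite{M03}]\label{fact:bu}
Let $\Sigma^d=\{z\in\mathbb{R}^{d+1}:\sum_i|z_i|=1\}$. Every continuous map $g:\Sigma^d\to\mathbb{R}^d$ with $g(-z)=-g(z)$ has a zero.
\end{fact}

\section{Overview of Our Approach}\label{sec:overview}

Here we reduce Theorems~\ref{thm:algorithm} and~\ref{thm:value} to two halving lemmas, which are proved in Section~\ref{sec:halving}. The proof of Theorem~\ref{thm:hardness} is independent of the rest and appears in Section~\ref{sec:hardness}.

There are three ingredients. First, we cannot afford to lose a constant on each of the $n$ degree constraints. We therefore represent a fractional solution as the average of a list of edge sets, each of which already has minimum degree at least $k$ (Section~\ref{sec:lists}). Second, apart from the degree constraints, at most $R=O(n/k)$ independent cut constraints can be tight at any one time (Section~\ref{sec:cuts}). Third, we merge the members of the list in pairs until only one is left. This preserves the degree constraints automatically, and the loss depends on $R$ rather than on $n$ (Section~\ref{sec:halvingOverview}).

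\subsection{A Relaxation by Lists of Covers}\label{sec:lists}

A \emph{cover} is a set $M\subseteq E$ that contains at least $k$ edges at every node. Let $P$ be the convex hull of the incidence vectors of covers. Our relaxation is
\[
\lp(G):=\min\{x(E):x\in P\cap Q\}.
\]
Clearly $kn/2\le\lp(G)\le\opt(G)$. The purpose of $P$ is to account for parity. For example, if each node of a triangle lacks one unit of degree, then the edges of the triangle can supply it at fractional cost $3/2$, but only at integral cost $2$.

\begin{definition}[Feasible list]
A list $\cM=(M_1,\dots,M_J)$ of covers, with repetitions allowed, is \emph{feasible} if its average $\frac1J\sum_i\chi^{M_i}$ belongs to $Q$. Its cost is $\cost(\cM):=\frac1J\sum_i|M_i|$.
\end{definition}

A feasible list of length $1$ is a kEC spanning subgraph. A long feasible list is easy to find.

\begin{lemma}\label{lem:initial}
The value $\lp(G)$ can be computed in polynomial time. For every $\eta>0$, one can compute in time polynomial in $n$ and $1/\eta$ a feasible list whose length is a power of $2$ and whose cost is at most $\lp(G)+\eta$.
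\end{lemma}
\begin{proof}
The complements of covers are exactly the simple $b$-matchings for $b(v)=\deg_G(v)-k$. Hence we can optimize over $P$ in polynomial time \cite{S03}, and so we can separate over $P$. We can separate over $Q$ by a minimum cut computation. By Fact~\ref{fact:gls}, we can find an optimal point $x^*\in P\cap Q$ and write it as a convex combination $x^*=\sum_{i=1}^p\lambda_i\chi^{M_i}$ of $p\le|E|+1$ covers.

Let $J$ be the smallest power of $2$ with $J\ge\max\{1,p|E|/\eta\}$. Take $\lfloor\lambda_iJ\rfloor$ copies of each $M_i$. Fill the remaining $\sum_i(\lambda_iJ-\lfloor\lambda_iJ\rfloor)<p$ positions with the cover $E$. The average of this list is at least $x^*$ in every coordinate, so the list is feasible. Its cost is at most $x^*(E)+p|E|/J$.
\end{proof}

\subsection{A Bound on the Minimum Cuts}\label{sec:cuts}

The next lemma is where we need $G$ to be simple.

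\begin{lemma}\label{lem:laminar}
Let $x\in[0,1]^E$ satisfy $x(\delta(v))\ge k$ for every node $v$. Let $\cL$ be a laminar family of sets $S$ with $|S|\ge2$ and $x(\delta(S))\le k$. Then $|\cL|\le R$.
\end{lemma}
\begin{proof}
A laminar family of sets of size at least $2$ has fewer than $n$ members, so we may assume $k\ge7$. A set $T$ of $t$ nodes spans at most $\binom t2$ edges, and therefore
\begin{equation}\label{eq:small}
x(\delta(T))\ge t(k+1-t).
\end{equation}
The right side exceeds $k$ for $2\le t\le k-1$. Hence every member of $\cL$ has at least $k$ nodes.

View $\cL$ as a forest under inclusion, and let $\ell$ be its number of leaves. At most $\ell$ members have two or more children. The members with exactly one child form at most $2\ell$ maximal chains, because each such chain lies directly above a leaf or above a member with two or more children. Divide every chain into triples of consecutive members, leaving at most two members over. If there are $q$ triples in total, then
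\[
|\cL|\le 2\ell+2\cdot 2\ell+3q=6\ell+3q .
\]

Consider a triple $S_1\supset S_2\supset S_3$. Let $S_4$ be the child of $S_3$, and let $T=S_1\setminus S_4$. Then $|T|\ge3$ and $x(\delta(T))\le x(\delta(S_1))+x(\delta(S_4))\le2k$. For $3\le t\le k-2$, the right side of \eqref{eq:small} is at least $3(k-2)>2k$. Hence $|T|\ge k-1\ge k/2$.

The leaves and the sets $T$ of all the triples are pairwise disjoint. Thus $\ell k+qk/2\le n$, which gives $6\ell+3q\le6n/k$.
\end{proof}

The standard uncrossing argument, as in \cite{J01}, turns this into a bound on the rank.

\begin{lemma}\label{lem:rank}
Let $x\in[0,1]^E$ satisfy $x(\delta(v))\ge k$ for every node $v$, and suppose that its minimum cuts have value at most $k$. Then there is a family $\cL$ of minimum cuts, at most $R$ of which are not singletons, with the following property. On the support of $x$, the vector $\chi^{\delta(S)}$ of every minimum cut $S$ is a linear combination of the vectors $\chi^{\delta(T)}$ with $T\in\cL$.
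\end{lemma}
\begin{proof}
Let $\cL$ be a maximal laminar family of minimum cuts. By Lemma~\ref{lem:laminar}, at most $R$ of its members are not singletons. If two minimum cuts $S,T$ cross, then $S\cap T$ and $S\cup T$ are cuts, and
\[
\chi^{\delta(S)}+\chi^{\delta(T)}=\chi^{\delta(S\cap T)}+\chi^{\delta(S\cup T)}+2\chi^{D},
\]
where $D$ is the set of edges between $S\setminus T$ and $T\setminus S$. Taking the inner product with $x$ shows that $S\cap T$ and $S\cup T$ are minimum cuts and that $x(D)=0$.

Suppose that the property fails, and choose a counterexample $S$ that crosses the fewest members of $\cL$. By the maximality of $\cL$, it crosses some $T\in\cL$. By laminarity, every member of $\cL$ that crosses $S\cap T$ or $S\cup T$ also crosses $S$, while $T$ crosses neither of these two sets. So neither of them is a counterexample. The identity above then shows that $S$ is not a counterexample either.
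\end{proof}

\subsection{A Halving Argument}\label{sec:halvingOverview}

The following two lemmas shorten a feasible list. The first is algorithmic. The second loses less, but it only asserts existence.

\begin{lemma}\label{lem:halveAlg}
Given a feasible list $\cM$ of length $2J$ with $\cost(\cM)\le kn$, one can compute in time polynomial in $n$ and $J$ a feasible list $\cM'$ of length $J$ with
\[
\cost(\cM')\le\cost(\cM)+\frac{2R}{J}\big(2+\log(Jk^2)\big).
\]
\end{lemma}

\begin{lemma}\label{lem:halveTop}
For every feasible list $\cM$ of length $2J$, there is a feasible list $\cM'$ of length $J$ with $\cost(\cM')\le\cost(\cM)+3R/J$.
\end{lemma}

We halve the list $\Theta(\log n)$ times, but the losses decay geometrically in the length of the list. The reason for the factor $1/J$ is that all $J$ pairs are merged together, so that they share the extra edges.

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
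Apply Lemma~\ref{lem:initial} with $\eta=1$, and then apply Lemma~\ref{lem:halveAlg} until the list has length $1$. If the cost ever exceeds $kn$, replace every member of the list by the subgraph from Fact~\ref{fact:sparse}. This gives a feasible list of smaller cost, so the hypothesis of Lemma~\ref{lem:halveAlg} can always be met. The final kEC spanning subgraph has size at most
\[
\lp(G)+1+\sum_{j\ge0}\frac{2R}{2^j}(2+j+2\log k)
=\lp(G)+1+(12+8\log k)R .
\]
This is at most $\opt(G)+(73+48\log k)n/k$. The approximation factor follows from $\opt(G)\ge kn/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
Lemma~\ref{lem:initial} and repeated applications of Lemma~\ref{lem:halveTop} give
\[
\opt(G)\le\lp(G)+\eta+\sum_{j\ge0}\frac{3R}{2^j}\le\lp(G)+\eta+\frac{36n}k
\]
for every $\eta>0$. Let $\eta$ tend to $0$, and use $\lp(G)\ge kn/2$.
\end{proof}

\section{From a Feasible List to a Shorter One}\label{sec:halving}

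In this section we prove Lemmas~\ref{lem:halveAlg} and~\ref{lem:halveTop}. Write the given list as $\cM=(A_1,B_1,\dots,A_J,B_J)$, and let $x^0\in Q$ be its average. The $i$-th new cover will contain $A_i\cap B_i$. It will follow $A_i$ on some stretches of the symmetric difference $A_i\triangle B_i$, and $B_i$ on the others.

\subsection{Building the necklace}

A \emph{link} is a pair $(i,e)$ with $e\in A_i\triangle B_i$. It is an $A$-link if $e\in A_i$, and a $B$-link otherwise. For every index $i$ and every node $v$, we divide the links $(i,e)$ with $e\in\delta(v)$ into \emph{beads}. We form as many disjoint pairs of an $A$-link and a $B$-link as possible, and each such pair is a \emph{full} bead. Every remaining link is a bead by itself. Beads formed at different nodes are regarded as different objects.

Every link lies in exactly two beads, one at each endpoint, and every bead contains at most two links. Hence the graph that has the beads as its nodes and the links as its edges is a disjoint union of paths and cycles. We number the beads $1,\dots,N$ by walking along these paths and cycles, one after another, and call the resulting sequence the \emph{necklace}. Every link joins two consecutive beads, except for one \emph{closing link} per cycle, which joins the first and the last bead of that cycle. Note that
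\begin{equation}\label{eq:N}
N\le2\sum_i|A_i\triangle B_i|\le4J\cdot\cost(\cM).
\end{equation}
If $N=0$, then the list $(A_1,\dots,A_J)$ proves both lemmas. We therefore assume $N\ge1$.

Let $\theta\in[0,1]^N$. We think of bead $j$ as requesting the amount $\theta_j$ of its $A$-link and the amount $1-\theta_j$ of its $B$-link. Each link receives the larger of its two requests. Formally, we define $y_i(\theta)\in[0,1]^E$ by
\[
y_i(\theta)_e=\begin{cases}
1&\text{if }e\in A_i\cap B_i,\\
\max\{\theta_j,\theta_{j'}\}&\text{if $(i,e)$ is an $A$-link with beads $j,j'$},\\
\max\{1-\theta_j,1-\theta_{j'}\}&\text{if $(i,e)$ is a $B$-link with beads $j,j'$},\\
0&\text{otherwise.}
\end{cases}
\]
Let $y(\theta):=\frac1J\sum_iy_i(\theta)$. If all the entries of $\theta$ equal $1/2$, then $y(\theta)=x^0$.

\begin{lemma}\label{lem:necklace}
For every $\theta\in[0,1]^N$:
\begin{enumerate}\itemsep0pt
\item[(a)] $y_i(\theta)(\delta(v))\ge k$ for every index $i$ and every node $v$;
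\item[(b)] $y(\theta)+y(\mathbf 1-\theta)\ge2x^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The two links of a full bead together receive at least $1$. The number of full beads of pair $i$ at $v$, plus the number of edges of $A_i\cap B_i$ at $v$, equals $\min\{|A_i\cap\delta(v)|,|B_i\cap\delta(v)|\}$. This is at least $k$, which proves (a). For (b), a link with bead $j$ receives at least $\theta_j+(1-\theta_j)=1$ in $y_i(\theta)$ and $y_i(\mathbf 1-\theta)$ together. Hence $y_i(\theta)+y_i(\mathbf 1-\theta)\ge\chi^{A_i}+\chi^{B_i}$.
\end{proof}

\subsection{Halving in polynomial time}

We maintain a partition of the necklace into \emph{segments} of consecutive beads. Each segment has a value in $[0,1]$, and $\theta_j$ is the value of the segment that contains bead $j$. A segment is \emph{fractional} if its value is neither $0$ nor $1$. A link is \emph{bought} if its two beads lie in different segments.

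Let $x_i$ be obtained from $y_i(\theta)$ by raising the coordinate $e$ to $1$ for every bought link $(i,e)$, and let $x:=\frac1J\sum_ix_i$. The two beads of a link that is not bought have the same value. So, for a fixed partition, $x$ is an affine function of the segment values. By Lemma~\ref{lem:necklace}(a),
\begin{equation}\label{eq:box}
x\in[0,1]^E\quad\text{and}\quad x(\delta(v))\ge k\ \text{ for all }v,
\qquad\text{whenever all segment values lie in }[0,1].
\end{equation}

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Algorithm 1.} Halving a feasible list of cost at most $kn$.
\begin{enumerate}\itemsep1pt
\item Partition the necklace into at most $R$ segments of at most $Jk^2$ beads each. Give every segment the value $1/2$.
\item While some fractional segment has at least two beads:
\begin{enumerate}\itemsep1pt
\item Split every such segment into two segments whose lengths differ by at most one. Both keep the old value.
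\item Fix the values of the non-fractional segments, and treat the other values as variables in $[0,1]$. Set them to an optimal vertex of the linear program $\min\{x(E):x\in Q\}$.
\end{enumerate}
\item Return the list of the supports of $x_1,\dots,x_J$.
\end{enumerate}
\end{minipage}}
\end{center}

Step 1 is possible because \eqref{eq:N} gives $N\le4Jkn\le R\cdot Jk^2$. After this step we have $x\ge x^0$, and so $x\in Q$. Splitting a segment can only increase $x$. Hence the linear program in Step 2(b) is always feasible, and $x\in Q$ holds throughout.

\begin{lemma}\label{lem:vertex}
After Step 2(b), at most $R$ segments are fractional.
\end{lemma}
\begin{proof}
Call a cut $S$ \emph{tight} if $x(\delta(S))=k$. If there are tight cuts, then they are the minimum cuts of $x$, and we let $\cL$ be the family from Lemma~\ref{lem:rank}. Otherwise let $\cL=\emptyset$.

Suppose that more than $R$ segments are fractional. Then there is a nonzero direction $d$, supported on the fractional segments, along which $x(\delta(T))$ is constant for every non-singleton $T\in\cL$. A short step along $d$ or along $-d$ keeps all segment values in $[0,1]$, so \eqref{eq:box} remains true in both directions. Consequently, every inequality in \eqref{eq:box} that holds with equality remains an equality along $d$. In particular, $x$ changes only on its support, and $x(\delta(T))$ is constant also for the singletons $T\in\cL$.

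By Lemma~\ref{lem:rank}, all tight cuts stay tight. The other cuts have positive slack. So short steps along both $d$ and $-d$ are feasible, which is impossible at a vertex.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:halveAlg}]
Run Algorithm 1. A non-fractional segment is never changed, and every iteration halves the lengths of the fractional segments, rounding up. Hence there are at most $\lceil\log(Jk^2)\rceil$ iterations. Each linear program has at most $N$ variables, its coefficients are polynomially bounded multiples of $1/J$, and it can be separated by a minimum cut computation. By Fact~\ref{fact:gls}, the running time is polynomial.

At the end, every fractional segment is a single bead, so all its links are bought. Thus every $x_i$ is integral, and by Lemma~\ref{lem:necklace}(a) it is the incidence vector of a cover. Since $x\in Q$, the returned list is feasible. Its cost is $x(E)$.

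It remains to bound $x(E)$. Buying a link increases it by at most $1/J$, and Step 2(b) does not increase it. By Lemma~\ref{lem:vertex}, every iteration splits at most $R$ segments, so the final number of segments is at most $R(2+\log(Jk^2))$. A boundary between two consecutive segments separates the beads of at most one link between consecutive beads and of at most one closing link. Hence at most $2R(2+\log(Jk^2))$ links are bought, and the bound follows.
\end{proof}

\subsection{Halving without the logarithm}

We now show that $2R$ breaks in the necklace are enough. In fact, they can be chosen so that both the resulting list and its mirror image, in which the roles of $A$ and $B$ are exchanged, are feasible. The usual proof of necklace splitting applies the Borsuk--Ulam theorem with one coordinate per measure. We cannot use one coordinate per cut. Instead, we use one coordinate for each possible \emph{rank} of the family of most violated cuts.

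\begin{proof}[Proof of Lemma~\ref{lem:halveTop}]
Let bead $j$ occupy the interval $[j-1,j]$. A point $z=(z_0,\dots,z_{2R})\in\Sigma^{2R}$ divides $[0,N]$ into consecutive intervals of lengths $N|z_0|,\dots,N|z_{2R}|$, using at most $2R$ \emph{break points}. Let $\theta_j(z)$ be the length of the part of $[j-1,j]$ that is covered by the intervals with $z_h>0$. Then $\theta(z)$ is continuous in $z$, and $\theta(-z)=\mathbf 1-\theta(z)$.

Fix $0<\eps<1/(J|E|)$ and define
\[
x(z):=(1-\eps)\,y(\theta(z))+\eps\mathbf 1 .
\]
This vector belongs to $(0,1]^E$ and is at least $y(\theta(z))$. By Lemma~\ref{lem:necklace},
\begin{equation}\label{eq:xz}
x(z)(\delta(v))\ge k\ \text{ for all }v,\qquad\text{and}\qquad x(z)+x(-z)\ge2x^0 .
\end{equation}

\paragraph{Finding the break points.}
We claim that there is a point $z$ with $x(z)\in Q$ and $x(-z)\in Q$. Suppose that there is none.

A \emph{signed cut} is a pair $(S,\sigma)$, where $S$ is a cut and $\sigma\in\{+1,-1\}$. Its \emph{value at $z$} is $x(\sigma z)(\delta(S))$. Its \emph{vector} is $(\chi^{\delta(S)},0)$ if $\sigma=+1$, and $(0,\chi^{\delta(S)})$ if $\sigma=-1$. Thus the value is the inner product of the vector with $(x(z),x(-z))$.

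Let $\mu(z)$ be the minimum value of a signed cut at $z$, and let $\cF(z)$ be the family of signed cuts that attain it. We have $\mu(z)<k$ by assumption. We also have $\mu(z)>0$, because $G$ is connected and $x(\pm z)$ is positive. Let $\rho(z)$ be the rank of the vectors of $\cF(z)$. For a family $\cF$ of signed cuts, let $-\cF$ be obtained by reversing all the signs. We need three properties.

\smallskip\noindent\textbf{\boldmath(1) $\cF(-z)=-\cF(z)\ne\cF(z)$, and $\rho(-z)=\rho(z)$.}
The two equalities follow from the definitions. By \eqref{eq:xz}, the values of $(S,+1)$ and $(S,-1)$ add up to at least $2x^0(\delta(S))\ge2k$. So they cannot both belong to $\cF(z)$. Since $\cF(z)$ is nonempty, it differs from $-\cF(z)$.

\smallskip\noindent\textbf{\boldmath(2) $1\le\rho(z)\le2R$.}
The lower bound holds because every signed cut has a nonzero vector. Suppose that the sign $\sigma$ occurs in $\cF(z)$. The cuts that occur with this sign are exactly the minimum cuts of $x(\sigma z)$. Their value is less than $k$, so by \eqref{eq:xz} none of them is a singleton. The support of $x(\sigma z)$ is all of $E$. By Lemma~\ref{lem:rank}, their vectors have rank at most $R$. Summing over the two signs gives the upper bound.

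\smallskip\noindent\textbf{\boldmath(3) If $z'$ is close enough to $z$ and $\rho(z')=\rho(z)$, then $\cF(z')=\cF(z)$.}
There are finitely many signed cuts and their values are continuous. Hence $\cF(z')\subseteq\cF(z)$ for all $z'$ near $z$. Suppose that the ranks are equal. Then the vector $a$ of any member of $\cF(z)$ can be written as $a=\sum_hc_ha_h$, where the $a_h$ are vectors of members of $\cF(z')$. Taking values at $z$ gives $\mu(z)=\mu(z)\sum_hc_h$, and so $\sum_hc_h=1$. Taking values at $z'$ now shows that $a$ has value $\mu(z')$. Hence this member belongs to $\cF(z')$.

\smallskip
From every pair $\{\cF,-\cF\}$ of distinct families, choose one family and call it \emph{positive}. For $r=1,\dots,2R$, let
\[
Z_r:=\{z\in\Sigma^{2R}:\rho(z)=r\text{ and }\cF(z)\text{ is positive}\}.
\]
By (1) and (2), the sets $Z_r$ and $-Z_r$ together cover $\Sigma^{2R}$. Define
\[
g_r(z):=\operatorname{dist}(z,-Z_r)-\operatorname{dist}(z,Z_r),
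\]
with $g_r:=0$ if $Z_r$ is empty. This function is continuous, and $g_r(-z)=-g_r(z)$. The points of $-Z_r$ have rank $r$ and a family that is not positive. So, by (3), no point of $Z_r$ is a limit of points of $-Z_r$. It follows that $g_r>0$ on $Z_r$ and $g_r<0$ on $-Z_r$. The map $(g_1,\dots,g_{2R})$ therefore has no zero. This contradicts Fact~\ref{fact:bu} and proves the claim.

\paragraph{Rounding at the break points.}
Let $z$ be as in the claim. Let $C_i$ and $D_i$ be the supports of $y_i(\theta(z))$ and $y_i(\theta(-z))$, respectively. They are covers by Lemma~\ref{lem:necklace}(a). The average of $(C_1,\dots,C_J)$ is at least $y(\theta(z))\ge x(z)-\eps\mathbf 1$. So its value on any cut is at least $k-\eps|E|>k-1/J$. This value is a multiple of $1/J$, and hence it is at least $k$. Thus $(C_1,\dots,C_J)$ is feasible, and by symmetry so is $(D_1,\dots,D_J)$.

Consider a link $(i,e)$ with beads $j<j'$. If the open interval $(j-1,j')$ contains no break point, then $\theta_j(z)=\theta_{j'}(z)\in\{0,1\}$. In this case $e$ belongs to exactly one of $C_i$ and $D_i$. A break point lies in this interval for at most two links between consecutive beads, and for at most one closing link. Therefore
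\[
\sum_i\big(|C_i|+|D_i|\big)\le\sum_i\big(|A_i|+|B_i|\big)+6R=2J\cdot\cost(\cM)+6R .
\]
The cheaper of the two lists has cost at most $\cost(\cM)+3R/J$.
\end{proof}

\section{From Hamiltonian Cycles to the Lower Bounds}\label{sec:hardness}

In this section we prove Theorem~\ref{thm:hardness}. We start from a Hamiltonicity problem whose hardness comes only from the degree constraints and from a family of disjoint sets of six nodes. We then add \emph{forced} edges that supply $k-2$ units of connectivity to each node and to each of these sets. An edge is forced if one of its endpoints has degree exactly $k$, so that every solution contains it. For vertex connectivity, $O(k)$ forced edges per node suffice, because many nodes can share the same $k-2$ neighbors. For edge connectivity we use $O(k^2)$ forced edges per node.

\subsection{A gap problem with disjoint local constraints}

Let $Y$ be a graph and let $\cT$ be a family of pairwise disjoint sets of six nodes. Call $F\subseteq E(Y)$ \emph{admissible} if it has at least two edges at every node and at least one edge leaving every $T\in\cT$. The next lemma is a quantitative reading of the textbook reduction from Vertex Cover to Hamiltonian Cycle \cite[Section~3.1.4]{GJ79}.

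\begin{lemma}\label{lem:gap}
There is a constant $\gamma>0$ such that, given $Y$ and $\cT$ with $|V(Y)|=p$, it is NP-hard to distinguish between the following cases.
\begin{itemize}\itemsep0pt
\item \textsc{Yes}: $Y$ has a Hamiltonian cycle.
\item \textsc{No}: every admissible set has at least $(1+\gamma)p$ edges.
\end{itemize}
\end{lemma}
\begin{proof}
There is a constant $\gamma_0>0$ for which the following is NP-hard \cite{CC06}. Given a cubic graph $X$ with $\nu$ nodes and an integer $1\le K\le\nu$, distinguish whether $X$ has a vertex cover of size $K$, or every vertex cover has size at least $K+\gamma_0\nu$.

For every edge $e=uv$ of $X$, the graph $Y$ contains a \emph{gadget}. It consists of two paths $u_1\dots u_6$ and $v_1\dots v_6$, called the \emph{sides} of $u$ and $v$, and the four edges $u_1v_3$, $v_1u_3$, $u_6v_4$, $v_6u_4$. The set $T_e=\{u_1,u_2,u_3,v_1,v_2,v_3\}$ is put in $\cT$. For every node $u$ of $X$, we concatenate its three sides into one path, by joining the last node of each side to the first node of the next. Finally, we add $K$ \emph{selector} nodes, each adjacent to both ends of all these $\nu$ paths. Thus $p=18\nu+K\le19\nu$.

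Suppose that $X$ has a vertex cover $U$ of size $K$. For every $u\in U$, walk through its three gadgets in order. In the gadget of $uv$, follow $u_1\dots u_6$ if $v\in U$, and follow $u_1u_2u_3v_1\dots v_6u_4u_5u_6$ otherwise. These $K$ paths partition the gadget nodes, and the selectors join them into a Hamiltonian cycle.

Conversely, let $F$ be admissible with $|F|=p+j$. The degrees in $F$ exceed $2$ by $2j$ in total. Call a gadget \emph{regular} if all its nodes have degree $2$ in $F$. At most $2j$ gadgets are not regular. Let $U_0$ consist of the endpoints of the corresponding edges of $X$, so that $|U_0|\le4j$.

Consider a regular gadget. The nodes $u_2,u_5,v_2,v_5$ have degree $2$ in $Y$, so $F$ contains all their edges. It follows that $u_1$ has an edge of $F$ leaving the gadget if and only if $u_1v_3\notin F$, which holds if and only if $v_3v_4\in F$. In the same way, $u_6$ has an edge of $F$ leaving the gadget if and only if $v_3v_4\in F$. In this case we call the side of $u$ \emph{active}. Symmetrically, the side of $v$ is active if $u_3u_4\in F$. If neither side were active, then no edge of $F$ would leave $T_e$. So at least one side is active.

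For a node $u\notin U_0$, either all three sides are active or none is. Let $U_1$ be the set of nodes of the first kind. Then $U_0\cup U_1$ is a vertex cover of $X$. Every node of $U_1$ accounts for two edges of $F$ at the selectors, and there are at most $2K+2j$ such edges. Hence $|U_0\cup U_1|\le K+5j$. If every vertex cover has size at least $K+\gamma_0\nu$, then $j\ge\gamma_0\nu/5\ge\gamma_0p/95$. We set $\gamma=\gamma_0/95$.
\end{proof}

We prove Theorem~\ref{thm:hardness} with $c=\gamma/5$. Since $k$ is fixed, we may assume that $p$ is as large as we like in terms of $k$. If a graph constructed below does not have the required connectivity, then we are in the \textsc{No} case, and this can be detected in polynomial time.

\subsection{Vertex connectivity}

\begin{proof}[Proof of Theorem~\ref{thm:hardness}(b)]
Let $s=6\lfloor(k-3)/6\rfloor$. Since $k\ge9$, we have $k/3\le s\le k-3$. List the nodes of $Y$, starting with the members of $\cT$ one after another. Divide the list into consecutive \emph{groups} of $s$ nodes, where the last group may be smaller. Every $T\in\cT$ lies inside one group, and there are at most $3p/k+1$ groups.

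To obtain $G$, add to $Y$ a clique of $k^2$ \emph{hubs}, and add $k-2$ \emph{guards} for every group. A guard is adjacent to all the nodes of its group, and to as many hubs as are needed to make its degree exactly $k$. Thus every guard has at least three hub neighbors. We choose them so that the guards of one group have pairwise disjoint sets of hub neighbors. All the edges at guards are forced, and their number is $f\le3kp+k^2$.

\smallskip\noindent\textbf{The \textsc{No} case.}
Let $H$ be a kVC spanning subgraph of $G$, and let $F=E(H)\cap E(Y)$. A node of $Y$ has exactly $k-2$ neighbors outside $Y$, so it has at least two edges in $F$. If no edge of $F$ left some $T\in\cT$, then the $k-2$ guards of its group would separate $T$ from the hubs. Hence $F$ is admissible, and $\opt(G)\ge f+(1+\gamma)p$.

\smallskip\noindent\textbf{The \textsc{Yes} case.}
Let $H$ consist of the edges at the guards, the clique of hubs, and a Hamiltonian cycle of $Y$. Delete any set $W$ of at most $k-1$ nodes. The surviving hubs form a nonempty clique. We show that every surviving node is connected to it.

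Consider first a group that has a surviving guard. Then one of its surviving guards has a surviving hub neighbor. Otherwise $W$ would contain one node for each deleted guard and at least three nodes for each surviving guard, all distinct, giving $|W|\ge(k-3)+3=k$. Hence all the surviving nodes of this group are connected to the hubs.

Suppose next that all $k-2$ guards of some group are deleted. Then $W$ contains at most one other node. Every other group has a surviving guard, and the rest of the Hamiltonian cycle is connected. So the surviving nodes of this group are connected to the hubs through another group.

Finally, a surviving guard has $k$ neighbors. One of them survives, and it is a hub or a node of $Y$. Thus $H$ is kVC, and $\opt(G)\le f+p+k^4$.

\smallskip
The ratio between the two bounds is at least
\[
1+\frac{\gamma p-k^4}{(3k+1)p+k^2+k^4},
\]
which exceeds $1+\gamma/(5k)$ for large $p$.
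\end{proof}

\subsection{Edge connectivity}

A bound of order $1/k^2$ on the approximation factor can also be obtained from the multigraph result of \cite{GGTW09}, by replacing every node with a dense graph. We use the same replacement in a direct proof.

\begin{proof}[Proof of Theorem~\ref{thm:hardness}(a)]
For $k=2$ take $G=Y$, and note that every 2EC spanning subgraph is admissible. Now let $k\ge3$.

Build a rooted tree whose leaves are the nodes of $Y$. For every $T\in\cT$, the root has a child whose own children are the six nodes of $T$. The other nodes of $Y$ are children of the root. This tree has at most $2p$ nodes, and every non-leaf node has degree at least $3$.

The graph $G$ contains a copy $K_a$ of the complete bipartite graph $K_{k,k}$ for every tree node $a$. The nodes on one side of $K_a$ are its \emph{ports}. Every non-root tree node $a$ also gets $k-2$ \emph{connectors}. Each of them is adjacent to $k-1$ ports of $a$ and to one port of the parent of $a$. All the edges defined so far are forced, and their number is $f\le4k^2p$. Finally, for every edge $ab$ of $Y$, we add an edge between a port of $a$ and a port of $b$, and we identify it with $ab$.

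\smallskip\noindent\textbf{The \textsc{No} case.}
Let $H$ be a kEC spanning subgraph of $G$, and let $F=E(H)\cap E(Y)$. For a non-root tree node $a$, take the copies and the connectors of all the tree nodes in the subtree of $a$. Apart from edges of $Y$, exactly $k-2$ edges leave this set. So at least two edges of $F$ leave it. Applying this to the leaves and to the members of $\cT$ shows that $F$ is admissible. Hence $\opt(G)\ge f+(1+\gamma)p$.

\smallskip\noindent\textbf{The \textsc{Yes} case.}
Take the $f$ forced edges and a Hamiltonian cycle of $Y$. Consider a partition of $V(G)$ into two nonempty sides. If it splits some $K_a$, then at least $k$ edges cross it, because $K_{k,k}$ is kEC. If all the copies lie on one side, then the other side contains a connector, and its $k$ edges cross.

Otherwise, the partition divides the tree nodes into two nonempty parts. Every tree edge between the parts contributes at least $k-2$ crossing edges, one for each connector. If both parts contain leaves, then the Hamiltonian cycle contributes two more. If one part contains no leaf, then at least three tree edges join the parts, and $3(k-2)\ge k$. So the subgraph is kEC, and $\opt(G)\le f+p$.

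\smallskip
The ratio between the two bounds is at least $1+\gamma/(4k^2+1)>1+\gamma/(5k^2)$.
\end{proof}

\end{document}
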